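\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{teo}{Theorem}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}[lema]{Proposition}
\newtheorem{teor}[lema]{Theorem}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\mean}{\mathfrak{m}}
\newcommand{\wt}{\widetilde}
\newcommand{\smin}{\setminus}
\newcommand{\ssq}{\subseteq}
\newcommand{\homeo}{\mathrm{Homeo}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\fix}{fix}

\title{Minimal actions of amenable groups on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
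We study when a closed surface can itself be a minimal set for an amenable group of homeomorphisms. This never happens if the Euler characteristic is negative. On the torus and the Klein bottle, it forces the group to have a metabelian subgroup of finite index. The group need not be finitely generated, and no smoothness is assumed.

For cyclic groups, the first statement follows from Fuller's periodic point theorem. In general the periodic points of one element do not yield an invariant set, and the proof instead plays the braiding of periodic orbits against an invariant mean. The sphere and the projective plane are not covered.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Poincar\'e's theory gives a complete list of the minimal sets of a circle homeomorphism. In dimension two, J\"ager, Kwakkel and Passeggi \cite{JKP}, building on \cite{Kw}, sorted the proper minimal sets of torus homeomorphisms into three types according to the shape of their complement. Passeggi and Xavier \cite{PX} treated surfaces of higher genus. One case precedes any such classification, namely that the minimal set is the whole surface. For a single homeomorphism it is decided by Fuller's theorem \cite{Ful}, which provides a periodic point whenever the Euler characteristic is non-zero. Only the torus and the Klein bottle remain, and both carry minimal homeomorphisms \cite{Par}.

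Here we replace the single homeomorphism by an amenable group. As in the cyclic case, every minimal set then supports an invariant measure. On the circle this settles the matter, since a minimal group with an invariant measure is conjugate to a group of isometries. On a surface it does not, because the area-preserving homeomorphisms act transitively. Fuller's argument also breaks down, as the periodic points of one element are moved around by the others. In fact, solvable groups can act on every closed surface without a global fixed point \cite{Pl}.

All surfaces are connected. We regard groups as discrete, so that a group is \emph{amenable} if the bounded functions on it have an invariant mean. A \emph{minimal set} of a group $G\ssq\homeo(S)$ is a non-empty closed invariant set in which every orbit is dense, and $G$ \emph{acts minimally} if $S$ is such a set. A group is \emph{virtually metabelian} if some subgroup of finite index has an abelian commutator subgroup.

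\begin{teo}[Structure Theorem]\label{t.main}
Let $S$ be a closed surface with $\chi(S)\leq0$, and let $G\ssq\homeo(S)$ be an amenable group which acts minimally. Then
\begin{enumerate}
\item $S$ is the torus or the Klein bottle, and
\item $G$ is virtually metabelian.
\end{enumerate}
\end{teo}

In (2), metabelian cannot be replaced by nilpotent or polycyclic, since the wreath product $\Z\wr\Z$ acts faithfully and minimally on $\T^2$ (Section~\ref{s.applications}). Together with the topological part of \cite{JKP}, the theorem gives the following.

\begin{cor}\label{c.sets}
Let $\M$ be a minimal set of an amenable group $G$ of homeomorphisms of a closed surface $S$.
\begin{itemize}
\item[(a)] If $\chi(S)<0$, then $\M$ is nowhere dense.
\item[(b)] If $S=\T^2$ and $G$ is not virtually metabelian, then $\M$ is nowhere dense. Its complement consists of disks, or of essential annuli and disks, or of one doubly essential domain and bounded disks.
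\end{itemize}
\end{cor}

\begin{cor}\label{c.groups}
On a closed surface with $\chi\leq 0$, no finitely generated group of intermediate growth acts faithfully and minimally, and no simple amenable group acts minimally.
\end{cor}

Related earlier results need more structure. Franks, Handel and Parwani \cite{FHP} obtained fixed points and finite orbits for abelian groups of $C^1$ diffeomorphisms. Franks and Handel \cite{FH} studied solvable groups of real-analytic area-preserving diffeomorphisms, and Shi \cite{Shi} studied minimal actions of amenable groups which are distal. The fine curve graph of Bowden, Hensel and Webb \cite{BHW,BHMMW,BHW2} gives strong restrictions on groups that contain an element acting loxodromically on it. To our knowledge, neither part of Theorem~\ref{t.main} was known for general amenable groups.

The proof looks at the elements of $G$ one at a time. Call an element \emph{chaotic} if it has a pseudo-Anosov piece relative to some finite invariant set. Such a piece may be confined to a small disk. We show that in a minimal amenable group this is impossible: every chaotic element is loxodromic on the fine curve graph. After passing to finite index, the commutator subgroup therefore contains no chaotic element. A non-trivial element which is not chaotic and has zero mean rotation must twist, either around an invariant island or along an essential curve. We exclude the first possibility on all surfaces, and the second in higher genus. On the torus, the second one produces a circle factor for a subgroup of finite index.

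Section~\ref{s.single} deals with a single homeomorphism and establishes the twisting alternative. Theorem~\ref{t.main} is proved in Section~\ref{s.groups}, and the corollaries in Section~\ref{s.applications}. Section~\ref{s.problems} records what remains open, in particular the case of the sphere.

\section{Twisting Constructions}\label{s.single}

\subsection{Notation}

In Sections~\ref{s.single} and~\ref{s.groups}, $S$ is a closed oriented surface of genus at least one, with a flat or hyperbolic metric. Adding the circle at infinity to the universal cover $\wt S$ gives a closed disk $\D$, to which all lifts of homeomorphisms extend. We write $\homeo_0(S)$ for the group of homeomorphisms isotopic to the identity. A \emph{natural lift} $\wt k$ of $k\in\homeo_0(S)$ is the endpoint of a lifted isotopy starting at the identity. It commutes with the deck transformations and fixes $\partial\D$ pointwise. It is unique if the genus is at least two.

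If $k$ preserves a probability measure $\nu$, then $\rho_\nu(\wt k)\in H_1(S,\R)$ denotes the mean rotation vector. It is affine and continuous in $\nu$, additive under composition of maps preserving $\nu$, and equivariant under conjugacy. A point is called \emph{recurrent} if it is recurrent in both directions of time.

\begin{teor}[Le Calvez \cite{LC05,LC06}; see also {\cite[\S1.2]{GLP}}]\label{t.lecalvez}
Suppose that $k\in\homeo_0(S)\smin\{\id\}$ preserves a probability measure $\nu$ of full support, and that $\rho_\nu(\wt k)=0$. Then $\wt k$ has a fixed point, and $k$ has a periodic point which is not fixed.
\end{teor}

Let $f$ be an orientation-preserving homeomorphism of a closed oriented surface $\Sigma$, possibly the sphere. We call $f$ \emph{chaotic} if some power of $f$ fixes a finite set $P$ with $\chi(\Sigma\smin P)<0$ and has a pseudo-Anosov component on $\Sigma\smin P$. If $f$ is not chaotic, then relative to any such set of periodic points some power of $f$ is isotopic to a multitwist, by the Nielsen--Thurston classification.

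\begin{lema}\label{l.kra}
Suppose that $f$ is not chaotic and is isotopic to the identity relative to a finite set $P$ with $\chi(\Sigma\smin P)<0$. Let $y_1,\dots,y_r\notin P$ be periodic points. Then there are pairwise disjoint simple loops in $\Sigma\smin P$ such that the loop traced by each $y_i$ under the isotopy is freely homotopic in $\Sigma\smin P$ to a power of one of them.
\end{lema}

\begin{proof}
Relative to $P\cup\{y_1,\dots,y_r\}$, a power of $f$ is a multitwist $\tau$. Relative to $P\cup\{y_i\}$, the class of $\tau$ is the push of $y_i$ along a power of its loop, which we may assume to be non-trivial. The push along a loop which is not a power of a simple one has a pseudo-Anosov component \cite{Kra}. So the loop is a power of a simple loop $c$, and the push is a product of twists about the boundary curves of a neighbourhood of $c$. A multitwist determines its curves, so a curve of $\tau$ is homotopic to $c$ in $\Sigma\smin P$.
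\end{proof}

\subsection{Returns near a periodic point}

We recall some forcing theory. An isotopy from the identity to $f$ can be deformed, relative to the points it fixes, into a \emph{maximal} isotopy $I$ \cite{BCL}. Let $\fix(I)$ be the set of points fixed throughout $I$. Let $D$ be a component of $\Sigma\smin\fix(I)$, and $\wt f$ the lift of $f$ to the universal cover $\wt D$ defined by $I$. By \cite{LC05}, $\Sigma\smin\fix(I)$ carries an oriented foliation such that each $x\in\wt D$ is joined to $\wt f(x)$ by a \emph{transverse} path, that is, one which crosses the lifted leaves from right to left. Concatenating these paths along an orbit gives its \emph{trajectory}.

A transverse path in $\wt D$ meets, once each, its two end leaves and the leaves separating them. We may freely replace it by another path meeting the same leaves. It is \emph{admissible} if it is compact and all its leaves are met by one trajectory. Two transverse paths $\gamma_1,\gamma_2$ through a leaf $\phi$ \emph{intersect transversally} if $\gamma_i$ meets leaves $\phi_i^-$ before $\phi$ and $\phi_i^+$ after $\phi$ with two properties. First, each of the triples $(\phi,\phi_1^\pm,\phi_2^\pm)$ consists of distinct leaves, none of which separates the other two. Secondly, every path from $\phi_1^-$ to $\phi_1^+$ meets every path from $\phi_2^-$ to $\phi_2^+$. We use two results of Le Calvez and Tal.
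\begin{itemize}
\item[(F1)] If two admissible paths intersect transversally, then the path which follows the first up to the intersection and continues along the second is admissible \cite[Proposition 20]{LT18}.
\item[(F2)] Let $\gamma$ be admissible and $U$ a deck transformation. If $\gamma$ and $U\gamma$ intersect transversally at $\gamma(t)=U\gamma(s)$ with $s<t$, then $\wt f^{\,r}(y)=Uy$ for some $y\in\wt D$ and $r\geq1$ \cite[Theorem M]{LT22}.
\end{itemize}

The proof of the next statement follows the distinction between trajectories that cross a band and those that visit it, as used in \cite{LT18,GLP}. We need a pseudo-Anosov component in place of the horseshoe obtained there.

\begin{prop}\label{p.returns}
Suppose that $f$ is not chaotic and that $\fix(I)\neq\emptyset$. Assume that $\Sigma$ is the sphere, or that $f$ preserves a probability measure $\nu$ of full support whose rotation vector for $I$ is zero. Let $z\in D$ be periodic, with $\wt f^{\,q}(\wt z)=R\wt z$. Let $T$ generate the maximal cyclic subgroup of the free group $\pi_1(D)$ containing $R$, so that $R$ is a positive power of $T$.

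Then $z$ has a disk neighbourhood $O$, with lift $\wt O\ni\wt z$, such that the following holds. If $x\in\wt O$ projects to a recurrent point and $\wt f^{\,n}(x)\in U\wt O$ with $n\geq1$ and $U\in\pi_1(D)$, then $U$ is a positive power of $T$.
\end{prop}

\begin{proof}
Parametrise the trajectory $\Gamma$ of $\wt z$ so that $\Gamma(t+1)=R\Gamma(t)$. Let $\phi_t$ be the leaf through $\Gamma(t)$, and $B=\bigcup_t\phi_t$. A transverse path which leaves $B$ cannot return to it. Choose $O$ so small that the trajectory of every point of $\wt O$ meets $\phi_t$ for $|t|\leq3$, and that some leaf separates $\wt O$ from $\wt f(\wt O)$.

Cyclic subgroups of free groups are separable. Hence $R$ lies in a subgroup $H$ of finite index such that $\Gamma/\langle R\rangle$ is a simple loop in $\wt D/H$. Simple loops are primitive, so the only elements of $H$ commuting with $R$ are its powers. Moreover,
\begin{equation}\label{e.overlap}
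U\in H\ \text{ and }\ U\phi_t\ssq B\text{ for all }t\in[0,1]\quad\Longrightarrow\quad U\in\langle R\rangle .
\end{equation}
Otherwise every leaf leaving the simple loop on one of its sides would return to it. The return map would be a homeomorphism of the loop, and $\wt D/H$ would be a closed surface. But $D$ is not compact.

Let $\gamma$ be the trajectory of a point $x\in\wt O$ with recurrent projection. Its projection to $\wt D/H$ is also recurrent. So for every compact subpath $\sigma$, the path $\gamma$ runs through translates $U\sigma$ with $U\in H$ at arbitrarily large positive and negative times.

\emph{Step 1: if one half of $\gamma$ lies in $B$, then $\gamma$ meets exactly the leaves of $B$.} Take any $\sigma$ which meets $\phi_t$ for $|t|\leq3$. A translate $U\sigma$ in the given half has $U\in\langle R\rangle$ by \eqref{e.overlap}, so $\sigma\ssq B$. Thus $\gamma\ssq B$. Now all the translates are by powers of $R$, and the exponents are unbounded in both directions.

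In the next two steps we suppose that neither half of $\gamma$ lies in $B$ and derive a contradiction. There is then a compact subpath $\sigma$ with endpoints outside $B$, which meets $\phi_t$ exactly for $t$ in an interval $(a,b)\supseteq[-3,3]$.

\emph{Step 2: $a$ and $b$ are finite.} Suppose that $a=-\infty$, the other case being symmetric. Then $\phi_0$ meets $R^i\sigma$ in a point $p_i$ for every $i\geq0$. Project the smallest segment of $\phi_0$ containing $p_0,\dots,p_n$ to $D$, and close it up along the projection of $\sigma$. The resulting cycle has class $e_n[R]\in H_1(\Sigma,\Z)$, where $|e_n|\leq n$.

Let $\Gamma'$ be a transverse loop which runs $j\geq0$ times through the projection of $\sigma$. Its intersections with the leaf segment all have the same sign, while the closing path contributes a bounded amount. Hence, with a suitable orientation of the intersection form,
\[
e_n\,[\Gamma']\wedge[R]\ \geq\ jn-O(1)\qquad(n\to\infty).
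\]
By recurrence there is such a loop with $j\geq1$. This is impossible on the sphere. In general it shows that $|e_n|\to\infty$. So there is a sign $\varepsilon$ such that $\varepsilon[\Gamma']\wedge[R]\geq j$ for all $\Gamma'$.

The rotation vector $\rho(y)$ of $\nu$-almost every $y\notin\fix(I)$ is a limit of normalised classes of transverse loops, obtained by closing its trajectory at close returns. Therefore $\varepsilon\rho(y)\wedge[R]\geq0$ almost everywhere. The inequality is strict almost everywhere near the projection of $x$, since these trajectories run through $\sigma$ with positive frequency. This contradicts the vanishing of the rotation vector of $\nu$.

\emph{Step 3: construction of periodic orbits.} Choose $U\in H$ such that $\gamma$ runs through $U\sigma$ after $\sigma$. As $\gamma$ does not return to $B$, we have $U\notin\langle R\rangle$, so $U$ and $R$ do not commute. None of $\phi_0$, $\phi_a$ and the initial leaf of $\sigma$ separates the other two. The same holds for $\phi_0$, $\phi_b$ and the final leaf. Each end leaf of $\sigma$ lies on one side of $\Gamma$.

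Suppose that both lie on the same side, say the left. For $1\leq i\leq4$, the path $R^i\sigma$ joins $\sigma$ from the left at level $a+i<b$, and $\sigma$ leaves $R^i\sigma$ to the left at level $b$. So they intersect transversally. Applying $U$, we see that (F2) applies to a piece of $\gamma$ and to $UR^i$.

If the end leaves lie on opposite sides, then $\sigma$ intersects $\Gamma$ transversally. By (F1), the path $\gamma'$ which follows $\gamma$ from the start of $\sigma$ to a point of $U\sigma$, and then follows $U\Gamma$ for as long as we like, is admissible. For large $i$, its last part intersects $UR^i\sigma\ssq UR^i\gamma'$ transversally, and (F2) applies again.

In both cases, $f$ has periodic points whose loops represent $UR^i$ for four values of $i$. Take a compact $\pi_1$-injective subsurface of $D$ carrying $U$ and $R$, and a non-empty finite set $P\ssq\fix(I)$ meeting each of its complementary disks. Then $U$ and $R$ freely generate a subgroup of $\pi_1(\Sigma\smin P)$. The corresponding cover is a pair of pants or a punctured torus. By Lemma~\ref{l.kra}, the four primitive elements $UR^i$ are represented in it by disjoint simple loops. No two of these are homotopic, even up to orientation, as one sees in homology. Neither surface contains four such loops, which is the desired contradiction.

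\emph{Step 4: conclusion.} Let $\wt f^{\,n}(x)\in U\wt O$. Step 1 applies to both $x$ and $U^{-1}\wt f^{\,n}(x)$, so $UB=B$. A power of $U$ lies in $H$, and hence in $\langle R\rangle$ by \eqref{e.overlap}. Thus $U\in\langle T\rangle$. Since a leaf separates $\wt O$ from $\wt f^{\,n}(x)$, the map $U$ moves the leaves of $B$ forwards, as $R$ does. So its exponent is positive.
\end{proof}

\subsection{Twisted islands}

Let $g$ be a natural lift, and let $E\ssq\wt S$ be a $g$-invariant continuum with non-empty interior and connected complement. A \emph{ray of $E$} is an arc in $\D$ from $E$ to $\partial\D$ whose interior lies in $\wt S\smin E$. We call $E$ a \emph{twisted island} of $g$ if there is $N$ such that, for any two rays $r,r_0$ of $E$, the interiors of $g^n(r)$ and $r_0$ are disjoint for at most $N$ values of $n\in\Z$.

For distinct fixed points $y\in\D$ and $p\in\wt S$ of $g$, let $\lk(y,p)$ be the number of turns of $y$ around $p$ along an isotopy from the identity to $g$ relative to $\partial\D$. It is symmetric on $\wt S$, and vanishes for $y\in\partial\D$.

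\begin{prop}\label{p.twist}
Suppose that $k$ satisfies the hypotheses of Theorem~\ref{t.lecalvez} and is not chaotic. Then one of the following holds.
\begin{itemize}
\item[(i)] A power of $\wt k$ has a twisted island.
\item[(ii)] There are a deck transformation $T\neq\id$ and a lift $\wt O\ssq\wt S$ of a disk around a periodic point with the following property. If $x\in\wt O$ projects to a recurrent point and $\wt k^n(x)\in U\wt O$ with $n\geq1$ and $U\in\pi_1(S)$, then $U$ is a positive power of $T$.
\end{itemize}
\end{prop}

\begin{proof}
Take a maximal isotopy $I$ defining $\wt k$. Since $\wt k$ has a fixed point, $\fix(I)\neq\emptyset$. Apply Proposition~\ref{p.returns} to a periodic point which is not fixed. If its loop is not contractible in $S$, we obtain (ii). So assume that it lifts to a periodic point $z$ of $\wt k$. The proposition then shows that all returns near $z$ are contractible. Hence, for every power of $\wt k$, recurrent points are dense near $z$.

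The trajectory of $z$ is a transverse loop in $\wt S$, which we put in general position. A complementary component on which the winding number has maximal modulus is a disk, and all leaves cross its boundary in the same direction. By the Poincar\'e--Bendixson theorem it contains a lift $p$ of a point of $\fix(I)$. So a power $g$ of $\wt k$ fixes $z$ and $p$, with $|\lk(z,p)|\geq2$. By symmetry we assume $\lk(z,p)\geq2$.

Extend $g$ by the identity to a sphere containing $\D$. The extension is not chaotic. Otherwise there would be a finite set $Q\ssq\wt S$ of periodic points and a loop in $\wt S\smin Q$ whose iterates have exponentially growing word length. But a power of $k$ is a multitwist relative to the projection $P$ of $Q$. So the $n$-th iterate of the projected loop is homotopic in $S\smin P$ to a loop with $O(n)$ edges in a fixed piecewise geodesic graph. Its lift crosses a fixed system of geodesic rays from $Q$ only $O(n)$ times, so the growth is linear.

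Choose a point $\infty\notin\D$ and a maximal isotopy of $g$ on the sphere which fixes $p$ and $\infty$, and along which every fixed point $y\in\D\smin\{p\}$ turns $\lk(y,p)-1$ times around $p$. By Proposition~\ref{p.returns}, $z$ has a small disk neighbourhood $O_z$ in which every return of a recurrent point winds positively around $p$. Likewise, every fixed point $y\neq p$ with $\lk(y,p)=0$ has a neighbourhood in which every such return winds negatively. No recurrent orbit meets both neighbourhoods, since a sufficiently close return would wind both ways. Consequently the continuum
\[
C=\overline{\textstyle\bigcup_{n\in\Z}g^n(O_z)}
\]
contains no fixed point $y\neq p$ with $\lk(y,p)=0$. In particular $C\ssq\wt S$. Let $E$ be the union of $C$ with the bounded components of $\wt S\smin C$. We show that $E$ is twisted.

Compactify $\D\smin E$ by its prime ends to a closed annulus. Let $\hat g$ be the lift of $g$ to the covering strip which fixes the outer boundary pointwise. We claim that there are $\theta\neq0$ and a point $\xi$ of the strip such that
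\begin{equation}\label{e.drift}
\hat g(\xi)=\xi+\theta\ \text{ with }\theta\in\Z,\qquad\text{or }\xi\text{ is on the inner boundary and }|\hat g^n(\xi)-\xi-n\theta|\leq1\ \ \forall n .
\end{equation}
This is clear if $\hat g$ has no fixed point on the inner boundary. If it has one, we argue as Cartwright and Littlewood \cite{CL}. Represent this prime end by crosscuts $c_i$ shrinking to a point $y\in\partial E\ssq C$. Each $c_i$ meets its image. Otherwise the region it cuts off and the image of this region would be strictly nested, although they have the same finite measure. Hence $y$ is fixed. Since $\hat g$ fixes the lifted prime end, the lifts of $c_i$ also meet their images for large $i$. This gives $\lk(y,w)=0$ for every fixed point $w\in E\smin\{y\}$. Taking $w=z$ shows that $y\neq p$. The property of $C$ then shows that $p\notin E$. So a lift $\xi$ of $p$ satisfies \eqref{e.drift} with $\theta=\lk(p,z)$.

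Now let $\hat r,\hat r_0$ be lifts of two rays, with outer endpoints in $[0,1)$. Translate $\xi$ by an integer so that it lies between $\hat r$ and $\hat r+1$. If $g^n(r)$ and $r_0$ have disjoint interiors, then $\hat g^n(\xi)$ lies between $\hat r_0-2$ and $\hat r_0+3$. By \eqref{e.drift}, this happens for at most $1+7/|\theta|$ values of $n$.
\end{proof}

\section{Minimal Actions of Amenable Groups}\label{s.groups}

In this section, $G$ is an amenable group of orientation-preserving homeomorphisms acting minimally on $S$. We put $G_0=G\cap\homeo_0(S)$. The group $\wt G_0$ of natural lifts of elements of $G_0$ is amenable as well. We fix a $G$-invariant probability measure $\mu$. Like every such measure, it has full support and no atoms.

Subgroups of finite index also act minimally. Indeed, the translates of a minimal set of a normal subgroup of finite index form a finite partition of $S$ into closed sets.

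We write $\mean$ for a bi-invariant mean on the group under consideration. For an element $g$ and a function $u\geq0$ on the group, invariance gives
\begin{equation}\label{e.mean}
\sup_h\sum_{n\in\Z}u(g^nh)<\infty\quad\text{or}\quad\sup_h\sum_{n\in\Z}u(hg^n)<\infty\qquad\Longrightarrow\qquad\mean(u)=0 .
\end{equation}

\subsection{Elements which twist}

\begin{lema}\label{l.island}
No element of $\wt G_0$ has a twisted island.
\end{lema}

\begin{proof}
The images of a twisted island under lifts of elements of $G$ are twisted islands of elements of $\wt G_0$. By minimality, their interiors cover $\wt S$. Let $\alpha$ be a geodesic line invariant under a deck transformation $T\neq\id$. Choose twisted islands $E_1,\dots,E_m$ of elements $g_1,\dots,g_m$ which meet $\alpha$ and whose $T$-orbits cover $\alpha$. Each $E_i$ has a ray $r_i$ contained in the closure of $\alpha$.

Call the signed distance from $\alpha$ the \emph{height}. For every non-empty compact $K\ssq\wt S$, choose a highest point of $K$, and let $r(K)$ be the geodesic ray going straight up from it. For $h\in\wt G_0$, the arc $r_i(h)=h^{-1}(r(hE_i))$ is a ray of $E_i$, and $r_i(hg_i^n)=g_i^{-n}(r_i(h))$. By \eqref{e.mean}, the set $B_i$ of all $h$ for which $r_i(h)$ and $r_i$ have disjoint interiors has mean zero.

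However, given $h$, choose $i$ such that $hE_i$ reaches the greatest height. Since $h$ commutes with $T$, no point of $h\alpha$ is higher. So the interior of $r(hE_i)$ misses $h\alpha$, and $h\in B_i$. Thus $\wt G_0=B_1\cup\dots\cup B_m$, a contradiction.
\end{proof}

\begin{lema}\label{l.axis}
If the genus is at least two, then no $k\in G_0$ satisfies alternative \textup{(ii)} of Proposition~\ref{p.twist}.
\end{lema}

\begin{proof}
Let $s\colon\wt S\to\R$ be the orthogonal projection to the axis of $T$, and $\ell$ the translation length. Let $\wt\mu$ be the lift of $\mu$. For $L>0$ and $h\in\wt G_0$, put
\[
u(h)=\wt\mu\{x\in\wt O: |s(hx)|\leq L\}.
\]
Up to null sets, the sets $\wt k^n\wt O$ are pairwise disjoint, and two points of their union with the same projection differ by a power of $T$. Since $h$ commutes with $T$, it follows that $\sum_nu(h\wt k^n)\leq1+2L/\ell$. So $\mean(u)=0$.

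The same applies to each image $\wt\psi\wt O$ with $\psi\in G$, together with the axis of $\wt\psi T\wt\psi^{-1}$. Two different axes have no endpoint in common. For large $L$, their projections $s,s'$ therefore satisfy $\min(|s|,|s'|)\leq L$ everywhere. If the two corresponding images of $\wt O$ overlapped, then $u+u'$ would be bounded below by the measure of the overlap. Hence overlapping images have the same axis. These images cover the connected set $\wt S$, so all the axes coincide. This axis is then invariant under $\pi_1(S)$, which is absurd.
\end{proof}

\subsection{Chaotic elements}

The \emph{fine curve graph} $\mathcal C^\dagger(S)$ has the essential simple closed curves as vertices. Two of them are adjacent if they are disjoint or, on the torus, meet in one point. This graph is Gromov hyperbolic \cite{BHW,BHMMW}. An isometry is \emph{loxodromic} if its iterates move a vertex away at linear speed.

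\begin{prop}\label{p.lox}
Every chaotic element $f\in G$ is loxodromic on $\mathcal C^\dagger(S)$.
\end{prop}

The proof occupies this subsection. Passing to a power, we assume that $f$ fixes a finite set $P$ and has a pseudo-Anosov component on a subsurface $W$ of $\Omega=S\smin P$, with dilatation $\lambda>1$. Give $\Omega$ a complete hyperbolic metric of finite area, and let $\Lambda^u,\Lambda^s$ be the invariant measured geodesic laminations in $W$. For $x,y$ in the universal cover $\wt\Omega$, let $\delta^u(x,y)$ be the mass of the lifted leaves of $\Lambda^s$ which separate $x$ from $y$. Define $\delta^s$ in the same way from $\Lambda^u$.

We first recall a construction of Handel and Fathi \cite{Han,Fat}. Some homeomorphism $f_0$ isotopic to $f$ multiplies $\delta^u$ by $\lambda$. For corresponding lifts, $\delta^u(\wt fx,\wt f_0x)$ defines a continuous function on $\Omega$ which vanishes near the cusps, and so is bounded. The same holds for $f^{-1}$ and $\delta^s$. Hence the limits
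\[
d^u(x,y)=\lim_{n\to\infty}\lambda^{-n}\delta^u(\wt f^{\,n}x,\wt f^{\,n}y),\qquad
d^s(x,y)=\lim_{n\to\infty}\lambda^{-n}\delta^s(\wt f^{-n}x,\wt f^{-n}y)
\]
are uniform. They are continuous pseudometrics, invariant under deck transformations, and they differ from $\delta^u,\delta^s$ by bounded amounts. For a path $\gamma$ in $\Omega$, let $\ell^u(\gamma)$ and $\ell^s(\gamma)$ be the diameters of a lift for $d^u$ and $d^s$. Then $f$ multiplies $\ell^u$ by $\lambda$ and $\ell^s$ by $\lambda^{-1}$. Put
\[
d(x,y)=\inf\{\max(\ell^u(\gamma),\ell^s(\gamma)):\gamma\text{ is a path in $\Omega$ from $x$ to $y$}\}.
\]
Paths deep in a cusp have small $\ell^u$ and $\ell^s$, so $d$ extends to a continuous pseudometric on $S$.

This pseudometric is not identically zero. Take two distinct regular interior periodic points of the pseudo-Anosov model. They are Nielsen equivalent to periodic points $x_1,x_2\in\Omega$ of $f$ \cite{Han,Boy}. For any lifts of $x_1,x_2$, the values of $d^u,d^s$ equal those of $\delta^u,\delta^s$ at the corresponding lifts of the model points. Their sum is bounded below in terms of the flat metric of the model, so $d(x_1,x_2)>0$.

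We call the classes of the relation $d=0$ \emph{cells}. They are permuted by $f$. They are continua, because open $d$-balls are connected. (Related decompositions are studied in \cite{GT}.) Let $X$ be the non-empty closed set of points which have no neighbourhood contained in a cell. A connected set which misses $X$ lies in one cell.

\begin{lema}\label{l.cross}
There is $L$ such that any two paths $\gamma,\gamma'$ in $\Omega$ with
\[
\ell^u(\gamma)\geq L,\quad\ell^s(\gamma)\leq1,\qquad\ell^s(\gamma')\geq L,\quad\ell^u(\gamma')\leq1
\]
intersect.
\end{lema}

\begin{proof}
Lift both paths, and shorten them so that their endpoints realise the large diameter. Let $J,J'$ be the geodesic segments with the same endpoints. There is a constant $M$, independent of $L$, which bounds the $\delta^s$-diameter of $\gamma\cup J$ and the $\delta^u$-diameter of $\gamma'\cup J'$.

We claim that for large $L$ the lifts can be chosen so that $J$ and $J'$ cross at a point $o$ at $\delta^u$-distance more than $2M$ from the ends of $J$, and at $\delta^s$-distance more than $2M$ from the ends of $J'$. Suppose that this fails along a sequence with $L\to\infty$. The permitted part of $J$ contains segments whose $\delta^u$-length tends to infinity and whose $\delta^s$-length tends to zero. Centre them at points of $\Lambda^s$ and pass to a limit. This gives a complete geodesic which meets the interior of $W$ and does not cross $\Lambda^u$. Since $\Lambda^u$ fills $W$, one of its ends is asymptotic to a leaf, and so accumulates on all of $\Lambda^u$. In the same way $J'$ yields a geodesic accumulating on all of $\Lambda^s$. These two geodesics cross in $\Omega$, and hence so do the approximating segments. This proves the claim.

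Choose lifted leaves $\sigma_1,\sigma_2$ of $\Lambda^s$ which cross $J$ on either side of $o$, at $\delta^u$-distance more than $M$ from $o$. They miss $\gamma'\cup J'$. Choose leaves $\sigma_1',\sigma_2'$ of $\Lambda^u$ for $J'$ in the same way. Let $Q$ be the intersection of the four closed half-planes which are bounded by these leaves and contain $o$. A subpath of $\gamma$ joins $\sigma_1$ to $\sigma_2$ in $Q$, and a subpath of $\gamma'$ joins $\sigma_1'$ to $\sigma_2'$ in $Q$. These sides alternate on $\partial Q$, because $J$ and $J'$ cross. So the paths meet.
\end{proof}

Call paths like $\gamma$ and $\gamma'$ in the lemma \emph{$u$-paths} and \emph{$s$-paths}. The image of a $u$-path under $f$ is a $u$-path, and the preimage of an $s$-path is an $s$-path. For $Y\ssq S$, define
\[
t^u(Y)=\inf\{n\in\Z:f^nY\text{ contains a $u$-path}\},\qquad
t^s(Y)=\sup\{n\in\Z:f^nY\text{ contains an $s$-path}\}.
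\]
Both numbers decrease by one when $Y$ is replaced by $fY$. They have two further properties.
\begin{itemize}
\item[(T1)] If $t^u(Y)\leq n\leq t^s(Y')$ for some $n\in\Z$, then $Y\cap Y'\neq\emptyset$.
\item[(T2)] For each $c>0$ there is $N(c)$ such that the following holds. If $Y$ contains a path in $\Omega$ of $d$-diameter at least $c$, then $t^u(Y)\leq N(c)$ or $t^s(Y)\geq-N(c)$.
\end{itemize}
The first is Lemma~\ref{l.cross}. For the second, iterate a subpath with $\max(\ell^u,\ell^s)=\min(c,1)$. Note that (T2) applies to every connected open set with $\diam_d>c$.

\begin{lema}\label{l.dense}
If $t^u(Y_n)\to-\infty$ or $t^s(Y_n)\to+\infty$, then every neighbourhood of a point of $X$ meets $Y_n$ for all large $n$.
\end{lema}

\begin{proof}
The neighbourhood contains a small disk $O$, relatively compact in $\Omega$, with $\diam_dO>0$. The function $\ell^u$ is bounded on paths in $O$, so $t^u(O)>-\infty$. By Poincar\'e recurrence for $\mu\times\mu$, there is $c>0$ such that $\diam_df^{-j}O>c$ for arbitrarily large $j$. By (T2), $t^s(O)>-\infty$. Now (T1) gives the first case, and the second is symmetric.
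\end{proof}

We now use amenability. Let $b<1$ be the largest measure of a cell. By compactness there is $c_0>0$ such that every set of measure more than $(1+b)/2$ has $\diam_d>c_0$. Fix a finite cover $\V$ of $S$ by open disks, so small that any two which intersect lie in a closed disk of measure less than $(1-b)/2$. Put
\[
G_N^+=\{h\in G:t^s(hV)<-N\ \ \forall V\in\V\},\qquad
G_N^-=\{h\in G:t^u(hV)>N\ \ \forall V\in\V\}.
\]

\begin{lema}\label{l.generic}
For every $N$ we have $\mean(G_N^+\cup G_N^-)=1$.
\end{lema}

\begin{proof}
Suppose that $f^nh$ and $f^{n'}h$ both lie outside this union. Then $t^s(hV)\geq n-N$ and $t^u(hV')\leq n'+N$ for some $V,V'\in\V$. By \eqref{e.mean}, it suffices to exclude $n-n'\geq2N+2N(c_0)$.

In that case $V$ and $V'$ intersect, by (T1). So they are both disjoint from a connected open set $V''$ of measure more than $(1+b)/2$. Apply (T2) to $f^jhV''$, where $j=n'+N+N(c_0)$. This gives $t^u(hV'')\leq n-N$ or $t^s(hV'')\geq n'+N$. Either inequality contradicts (T1).
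\end{proof}

The sets $G_N^\pm$ decrease with $N$. Replacing $f$ by $f^{-1}$ if necessary, we assume that $\mean(G_N^+)\geq1/2$ for all $N$.

\begin{lema}\label{l.avoid}
Let $Y_1,\dots,Y_r\ssq S$ satisfy $\diam_df^{-n}Y_i\to0$ as $n\to+\infty$, and let $h_n\in G_{2n}^+$. Then for large $n$ there are $V_n\in\V$ and paths $a_n\ssq h_nV_n\smin\bigcup_iY_i$ such that $t^u(a_n)\to-\infty$. The paths may be chosen to miss any given finite set.
\end{lema}

\begin{proof}
One of the sets $f^{-n}h_nV$ has $d$-diameter at least $\diam_d(S)/\#\V$. It contains a path, missing a prescribed finite set, whose endpoints are at least half this far apart. Consider the $d$-distance from its initial point. On the sets $f^{-n}Y_i$, this function takes values in $r$ intervals whose lengths tend to zero. So for large $n$ there is a subpath which misses these sets and has $d$-diameter at least $c$, where $c>0$ is independent of $n$. It has $t^s<-n$, and hence $t^u\leq N(c)$ by (T2). Let $a_n$ be its image under $f^n$.
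\end{proof}

As a first consequence, \emph{the complement of a cell $K$ is connected}. Each component of $S\smin K$ meets $X$, since otherwise its closure would lie in a cell, necessarily $K$. By Lemmas~\ref{l.avoid} and~\ref{l.dense}, any two components are met by a single path in $S\smin K$.

The next lemma compares the cells of $f$ with those of a conjugate. It plays the role which Behrstock's inequality \cite{Beh} plays for mapping class groups.

\begin{lema}\label{l.compare}
For each $\psi\in G$, one of the following holds.
\begin{itemize}
\item[(a)] There are cells $K_1,K_2$ with $K_1\cup\psi K_2=S$.
\item[(b)] For every cell $K$, we have $\diam_df^{-j}\psi K\to0$ as $j\to+\infty$.
\end{itemize}
\end{lema}

\begin{proof}
If $X\ssq\psi K_2$ for some cell $K_2$, then the connected set $S\smin\psi K_2$ lies in one cell, and (a) holds. Assume that there is no such $K_2$.

Transport all our constructions by $\psi$ to $f'=\psi f\psi^{-1}$, and mark them with primes. By Lemma~\ref{l.generic}, each $G_N^+$ meets $\psi G_N^+$ or $\psi G_N^-$, and one of these alternatives holds for all $N$. In the second case, replace $f'$ by its inverse. This does not change $d'$ or $X'=\psi X$.

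Let $K'=\psi K$. Apply Lemma~\ref{l.avoid} to $f'$ and $K'$, with elements $h_n$ which also belong to $G_{2n}^+$. We obtain paths $a_n$ in $\Omega\smin K'$ with
\[
t'^{\,u}(a_n)\to-\infty\qquad\text{and}\qquad t^s(a_n)\to-\infty .
\]

We claim that $t^u(a_n)\to-\infty$ as well. Otherwise $t^u(a_n)\geq-M$ along a subsequence. If $c>0$ and $j>M+N(c)$, then (T2) gives $\diam_df^{-j}a_n<c$ for large $n$ in this subsequence. The paths $a_n$ approach every point of $X'$, by Lemma~\ref{l.dense}. So $\diam_df^{-j}X'\leq c$, and Lemma~\ref{l.avoid} applies to $f$ and $X'$. The resulting paths miss $X'$, so each lies in one cell of $d'$. They approach every point of $X$. Hence $X$ lies in one cell of $d'$, contrary to our assumption.

Now suppose that $\diam_df^{-j}K'>c>0$ for infinitely many $j>0$. For such $j$, pick $n$ with $t^u(a_n)\leq-j-N(c)$. Let $O_j$ be a connected open neighbourhood of $K'$ which misses $a_n$ and lies within distance $1/j$ of $K'$ in the metric of $S$. By (T1), $t^s(f^{-j}O_j)<-N(c)$. By (T2), $t^u(O_j)\leq N(c)-j$. Lemma~\ref{l.dense} gives $X\ssq K'$, which is again excluded. So (b) holds.
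\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.lox}]
\emph{Step 1: cells have measure zero.} Suppose that $b>0$. Let $Y$ be the union of the finitely many cells of measure $b$, and $Y_0$ the support of $\mu|_Y$. Then $\emptyset\neq Y_0\neq S$. Let $\psi\in G$.

In case (a) of Lemma~\ref{l.compare}, we have $\mu(K_1)+\mu(K_2)\geq1$. Two distinct cells have total measure less than one, since they cannot cover $S$. So $K_1=K_2=Y$. The interior of $Y$ lies in $Y_0$, and the closure of $S\smin Y$ lies in $\psi Y_0$. Hence $Y_0\cup\psi Y_0=S$.

In case (b), let $Z=\{(x,y):d(x,y)=0\}$. Every pair in $(\psi\times\psi)Z$ which is recurrent under $f\times f$ lies in $Z$. The two sets have the same measure for $\mu\times\mu$, so they agree up to a null set. Hence $\psi Y=Y$ up to a null set, and $\psi Y_0=Y_0$.

Thus the translates of the open set $S\smin Y_0$ are equal or disjoint. They cover $S$ by minimality, which contradicts connectedness.

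It follows that $X=S$ and that (b) holds for every $\psi$. By Lemmas~\ref{l.avoid} and~\ref{l.dense}, every finite union of $G$-translates of cells has a connected and dense complement. The same is then true for its closed subsets.

\emph{Step 2: each cell lies in an open disk.} We use \v Cech homology with coefficients in $\Z/2$. Say that a compact set $Y$ \emph{carries} a class $e\in H_1(S)$ if $e$ lies in the image of $H_1(Y)$. If $S\smin Y$ is non-empty and connected, then $H_1(Y)\to H_1(S)$ is injective by duality. Suppose that $Y_1,Y_2$ are closed subsets of a finite union of translates of cells, and that both carry $e$. The two representatives then agree in $H_1(Y_1\cup Y_2)$. By the Mayer--Vietoris sequence, $Y_1\cap Y_2$ carries $e$.

Suppose that a cell $K$ carries $e\neq0$, and let $G_e$ be the stabiliser of $e$. Every finite intersection of sets $\psi K$ with $\psi\in G_e$ carries $e$, and so is non-empty. Therefore $\bigcap_{\psi\in G_e}\psi K$ is a non-empty proper closed $G_e$-invariant set. This is impossible, since $G_e$ has finite index. So $K$ carries no non-zero class, and its complement is connected. It therefore has a neighbourhood which is a compact connected subsurface with the same two properties, that is, a disk.

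\emph{Step 3: a Lipschitz function on $\mathcal C^\dagger(S)$.} By Step 2 and compactness, the $d$-diameters of essential curves are bounded away from zero. Let $Y$ be an essential simple closed curve with at most one point removed. Every iterate of $Y$ contains a path in $\Omega$ of $d$-diameter at least $c$, with a uniform $c>0$. As $Y$ is not dense, Lemma~\ref{l.dense} gives $t^u(Y)>-\infty$ and $t^s(Y)<+\infty$. Applying (T2) to all iterates, we see that both numbers are finite and that
\[
t^u(Y)\leq t^s(Y)+2N(c)+1 .
\]
With (T1), this gives $|t^u(Y)-t^u(Y')|\leq2N(c)$ for any two disjoint sets of this kind.

If $\alpha,\alpha'$ are adjacent vertices, then $\alpha\smin\alpha'$ is disjoint both from $\alpha'$ and from a parallel copy of $\alpha$. So $|t^u(\alpha)-t^u(\alpha')|\leq6N(c)$. Since $t^u(f^n\alpha)=t^u(\alpha)-n$, the map $f$ is loxodromic.
\end{proof}

\begin{lema}\label{l.commutator}
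After replacing $G$ by a subgroup of finite index, its image in the mapping class group is torsion-free and abelian, and $A=[G,G]$ is a subgroup of $G_0$ without chaotic elements.
\end{lema}

\begin{proof}
Mapping class groups are virtually torsion-free, and their amenable subgroups are virtually abelian \cite{Iv}. Suppose that $G$ has an element which is loxodromic on $\mathcal C^\dagger(S)$. As $G$ contains no non-abelian free group, a subgroup of index at most two fixes a point of the Gromov boundary. The associated Busemann quasicharacter is non-zero exactly on the loxodromic elements, and it is a homomorphism by amenability \cite[Section 3]{CCMT}. So it vanishes on the commutator subgroup. Now apply Proposition~\ref{p.lox}.
\end{proof}

These properties pass to further subgroups of finite index, and we assume them from now on.

\subsection{Surfaces of higher genus}

We need one more known result.

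\begin{teor}[Garc\'ia-Sassi, Guih\'eneuf and Lessa {\cite[Theorem A]{GGL}}]\label{t.ggl}
Let $S$ have genus at least two, and let $k\in\homeo_0(S)$. The set of rotation vectors of ergodic measures of $k$ is a finite union of pieces of two kinds. A piece of the first kind lies on a line through the origin. A piece of the second kind has a convex closure, in which rotation vectors of periodic orbits are dense.
\end{teor}

If $k$ is not chaotic, then by Lemma~\ref{l.kra} with $P=\emptyset$, its periodic rotation vectors lie on finitely many lines through the origin. So the same is true for all its ergodic rotation vectors.

\begin{prop}\label{p.genus}
The surface $S$ is the torus.
\end{prop}

\begin{proof}
Suppose that the genus is at least two, and write $\rho_\nu(k)$ for $\rho_\nu(\wt k)$. By Proposition~\ref{p.twist} and Lemmas~\ref{l.island} and~\ref{l.axis},
\begin{equation}\label{e.nonzero}
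\rho_\nu(k)\neq0\quad\text{for all }k\in A\smin\{\id\}\text{ and all $k$-invariant $\nu$ of full support.}
\end{equation}
In particular $\rho_\mu$ is injective on $A$, so $A$ is abelian.

If $A$ is trivial, then $G$ is abelian. Each element has a power with a fixed point \cite{Ful}. The fixed set of this power is $G$-invariant, so the element has finite order. A non-trivial homeomorphism of $S$ of finite order has a non-trivial mapping class. Hence $G$ is trivial, which is absurd.

So let $k_0\in A\smin\{\id\}$. The fixed points of $\wt k_0$ project to a compact $A$-invariant set, which is non-empty by the Lefschetz theorem. Let $\nu$ be an extremal $A$-invariant probability measure on it. Then $\rho_\nu(k_0)=0$. Passing to finite index before making these choices, we may assume that the group of matrices $g_*$ induced by $G$ on $H_1(S,\R)$ has irreducible Zariski closure.

We claim that for each $k\in A$, the vectors $\rho_{g\nu}(k)$ with $g\in G$ lie on a single line through the origin. Each $g\nu$ is an extremal $A$-invariant measure. The pointwise rotation vector of $k$ is an $A$-invariant function, and so is $g\nu$-almost everywhere constant. Thus $\rho_{g\nu}(k)$ is an ergodic rotation vector of $k$, and these vectors lie on finitely many lines.

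Next, for an integer combination $a=\sum n_i(g_i)_*$, put $a\cdot k=\prod g_ik^{n_i}g_i^{-1}$. This depends only on the matrix $a$, because $\rho_\mu(a\cdot k)=a\rho_\mu(k)$. The additive map $a\mapsto\rho_\nu(a\cdot k)$ extends to a linear map $\Psi$ on real matrices, and
\[
\rho_{g\nu}(k)=g_*\rho_\nu(g^{-1}kg)=g_*\Psi(g_*^{-1}).
\]
The right side is a regular function of $g_*$. By irreducibility, its values lie on just one of the lines. This proves the claim.

By amenability, the closed convex hull of $G\nu$ contains a $G$-invariant measure $\bar\nu$. It has full support, and $\rho_{\bar\nu}(k)$ is collinear with $\rho_\nu(k)$ for every $k\in A$. By \eqref{e.nonzero}, $w=\rho_{\bar\nu}(k_0)\neq0$. So $\rho_\nu$ does not vanish identically on $A$, and we choose $k_1\in A$ with $v=\rho_\nu(k_1)\neq0$. For every $n\in\Z$,
\[
\rho_\nu(k_0^nk_1)=v,\qquad\rho_{\bar\nu}(k_0^nk_1)=nw+\rho_{\bar\nu}(k_1)\in\R v .
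\]
For a suitable $n$, the second vector is a negative multiple of $v$. Then $k_0^nk_1\neq\id$ has zero rotation vector for a strict convex combination of $\nu$ and $\bar\nu$. This contradicts \eqref{e.nonzero}.
\end{proof}

\subsection{The torus}

Now let $S=\T^2$. The mean rotation vector defines a homomorphism $A\to\R^2/\Z^2$. If it is injective, then $G$ is metabelian. It remains to treat the other case.

\begin{lema}\label{l.factor}
Suppose that this homomorphism is not injective. After a linear change of coordinates and a passage to index at most two, there is a continuous $\Z^2$-periodic function $u$ with the following property. For $\Phi(x)=x_2+u(x)$, the difference $\Phi\circ\wt\psi-\Phi$ is constant for every lift $\wt\psi$ of every $\psi\in G$.
\end{lema}

\begin{proof}
Take $k\neq\id$ in the kernel. By Lemma~\ref{l.island}, alternative (ii) of Proposition~\ref{p.twist} holds. So in suitable coordinates, a power $g$ of $\wt k$ has points $p,z$ with $g(p)=p$ and $g(z)=z+(l,0)$, where $l\in\Z\smin\{0\}$. A torus homeomorphism whose rotation set has interior is chaotic \cite{Fr,LM}. So the rotation set of $g$ is a non-degenerate horizontal segment containing $0$. By D\'avalos's theorem \cite{Dav}, this implies that $|g^n(x)_2-x_2|$ is bounded independently of $n$ and $x$.

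Let $M$ be a large integer, and let $E^\pm$ be the closure of $\bigcup_ng^n\{\pm x_2\geq M\}$. These sets are disjoint, connected, and invariant under $g$ and under horizontal integer translations. They are separated by a horizontal strip containing $p$ and $z$. Call an arc a \emph{crossing} of $E^\pm$ if it joins $E^-$ to $E^+$ and its interior misses both sets. Crossings lie in $Q=\{|x_2|\leq M\}$.

Let $\alpha\ssq\T^2$ be a closed geodesic which is not horizontal. For $h\in G_0$, the preimage of $h\alpha$ in $\R^2$ contains a crossing $a$. Let $\tau(a)$ be the signed number of horizontal translates of $a$ which separate $z$ from $p$ in the complement of $E^-\cup E^+$. Another crossing in the same preimage changes $\tau$ by at most $2$. Moreover $\tau(ga)=\tau(a)-l$, and $|\tau(a)|$ is bounded in terms of $\diam a$. By \eqref{e.mean}, for every $L$,
\begin{equation}\label{e.short}
\mean\{h\in G_0:\text{the preimage of $h\alpha$ contains a crossing of diameter}\leq L\}=0 .
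\end{equation}
For $\psi\in G$, the same holds for crossings of $\wt\psi E^\pm$, provided $\alpha$ is not parallel to $\psi_*(1,0)$ either.

We claim that $\wt\psi(\R\times\{0\})$ has vertical width at most $4M+2$. Otherwise, for a suitable lift $\wt\psi$, both lines $\wt\psi(\R\times\{\pm M\})$ contain arcs across $Q$. Every sufficiently long arc in $Q$ then has a horizontal translate which meets both lines, and hence contains a crossing of $\wt\psi E^\pm$. On the other hand, the crossings of $\wt\psi E^\pm$ contained in $Q$ have bounded diameter. If $\psi_*$ preserves the horizontal direction, this is because either line cuts $Q$ into uniformly bounded pieces. If not, it is because the region between the lines meets $Q$ in a bounded set. So every $h$ lies in one of two sets of the form \eqref{e.short}, a contradiction.

In particular, $G$ preserves the horizontal direction. Pass to the subgroup which preserves its orientation. For $\psi$ in this subgroup, $\Delta_\psi(x)=\wt\psi(x)_2-x_2$ is a function on $\T^2$ whose oscillation is bounded independently of $\psi$. So $\beta(\psi,x)=\Delta_\psi(x)-\int\Delta_\psi\,d\mu$ is a bounded cocycle.

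We finish with the Gottschalk--Hedlund argument; compare \cite{J}. Both $u=\sup_\psi\beta(\psi,\cdot)$ and $u'=\inf_\psi\beta(\psi,\cdot)$ solve the equation $u(x)-u(\psi x)=\beta(\psi,x)$. The difference $u-u'$ is invariant and lower semicontinuous, hence constant. So $u$ is both lower and upper semicontinuous, and $\Phi\circ\wt\psi-\Phi=\int\Delta_\psi\,d\mu$.
\end{proof}

\begin{lema}\label{l.abelian}
In the situation of Lemma~\ref{l.factor}, the group $A=[G,G]$ is abelian.
\end{lema}

\begin{proof}
We first show that the sets $\{\Phi<t\}$ are connected. Let $\Phi'(x)$ be the infimum of all $t$ such that $x$ is joined to a lower half-plane inside $\{\Phi<t\}$. Then $\Phi'-\Phi$ is an invariant upper semicontinuous function on $\T^2$, and so is constant. It vanishes at a point where $\Phi$ attains its maximum along a downward vertical ray. So $\Phi'=\Phi$, as required. The same argument applies to $\{\Phi>t\}$. It follows that these sets are simply connected, and that $\{t<\Phi<t'\}$ projects to an open horizontal annulus in $\T^2$ when $0<t'-t<1$.

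Suppose that $k=[k_1,k_2]\neq\id$ with $k_1,k_2\in A$, and put $\wt k=[\wt k_1,\wt k_2]$. The group $A$ preserves $\Phi$ modulo one, and $\wt k$ preserves $\Phi$. The rotation vector of $\wt k$ vanishes for every $A$-invariant measure. By Lemma~\ref{l.island}, alternative (ii) of Proposition~\ref{p.twist} holds, necessarily with a horizontal $T$. So the horizontal rotation number of $\wt k$ is non-zero on a set of positive measure. Its integral over the preimage under $\Phi$ of any Borel subset of $\R/\Z$ is zero. The image of $\mu$ in $\R/\Z$ has no atoms, being invariant under a dense group of rotations. Hence there are $q\geq1$ and infinitely many $t\in[0,1]$ such that the level $\{\Phi=t\}$ contains lifts of two recurrent points, one with negative rotation number and one with rotation number greater than $1/q$.

Put $g=\wt k^q$, and let
\[
F^+=\{x:g(x)=x+(1,0)\},\qquad F^0=\{y:g(y)=y\}.
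\]
In an open annulus with a finite invariant measure of full support, every rational number strictly between the rotation numbers of two recurrent points is realised by a periodic orbit whose period is its denominator \cite[Theorem 2.1]{GLP}. Apply this in arbitrarily thin annuli around each of the above levels. By compactness, each such level contains points $x_t\in F^+$ and $y_t\in F^0$, which we choose in a fixed bounded set.

Let $(g_s)$ be a lifted isotopy from the identity to $g$. For $x\in F^+$ and $y\in F^0$, the paths $s\mapsto g_s(x)-g_s(y)+(n,0)$ with $n\in\Z$ join up to a curve in $\R^2\smin\{0\}$. Its total change of argument $\omega(x,y)$ is an odd multiple of $\pi$, and is locally constant on $F^+\times F^0$.

Suppose that $\Phi(x)>t>\Phi(y)$. On the simply connected set $\{\Phi>t\}\times\{\Phi<t\}$, let $\vartheta$ be the branch of $\arg(x-y)$ which lies in $(0,\pi)$ when $x$ is very high and $y$ is very low. The change of argument along the isotopy is $\vartheta(gx,gy)-\vartheta(x,y)$. This is clear for such distant pairs, and follows in general by connectedness. Further, $\vartheta(x+(n,0),y)$ tends to $0$ as $n\to+\infty$ and to $\pi$ as $n\to-\infty$. To see this, move $x$ up and $y$ down along fixed paths. So $\omega(x,y)=-\pi$. In the same way, $\omega(x,y)=\pi$ if $\Phi(x)<\Phi(y)$.

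Thus $\omega(x_t,y_{t'})\neq\omega(x_{t'},y_t)$ whenever $t\neq t'$. This contradicts local constancy at an accumulation point of the pairs $(x_t,y_t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
If $S$ is not orientable, replace it by its orientation cover, and $G$ by the group of all lifts. This group is amenable and acts minimally. Passing to finite index, we may assume that $G$ preserves the orientation and is as in Lemma~\ref{l.commutator}. Proposition~\ref{p.genus} gives (1). Part (2) holds if the mean rotation vector is injective on $A$, and follows from Lemmas~\ref{l.factor} and~\ref{l.abelian} otherwise.
\end{proof}

\section{Special Cases and Applications}\label{s.applications}

\subsection{Minimal sets and particular groups}

\begin{proof}[Proof of Corollary~\ref{c.sets}]
By Theorem~\ref{t.main}, $\M\neq S$ in both cases. So $\partial\M$ is a non-empty closed invariant subset of $\M$, and $\M=\partial\M$ is nowhere dense. The trichotomy in (b) is \cite[Proposition 3.1]{JKP} for cyclic groups. The dynamics enters that proof only through minimality and through the fact that filling in a domain commutes with homeomorphisms. It therefore applies to every group.
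\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.groups}]
A finitely generated virtually metabelian group has polynomial or exponential growth, by the Milnor--Wolf theorem. A minimal action of a simple group is faithful, and the group is infinite. An infinite simple group is not virtually metabelian.
\end{proof}

\subsection{Sharpness}

Let $f$ be a minimal translation of $\T^2$, and let $g(x_1,x_2)=(x_1,x_2+\varphi(x_1))$, where $\varphi$ is real-analytic with infinitely many non-zero Fourier coefficients. The conjugates $f^ngf^{-n}$ commute. They are independent, since a relation between them would give a non-zero polynomial with infinitely many roots. So $f$ and $g$ generate a copy of $\Z\wr\Z$ which acts minimally.

Amenability cannot be weakened to the existence of an invariant measure, as the group of all area-preserving homeomorphisms shows. Minimality cannot be weakened to the existence of a dense orbit, as a single pseudo-Anosov map shows.

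\section{Remarks and Problems}\label{s.problems}

Our arguments use the circle at infinity and the fine curve graph, and do not apply when $\chi(S)>0$. There is also a new difficulty in that case. A dense subgroup of $\mathrm{SO}(3)$ acts minimally without any twisting, and its non-amenability has algebraic reasons.

\begin{problem}[Positive Euler characteristic]
Can an amenable group act minimally on the sphere or on the projective plane?
\end{problem}

The invariant mean is used above in place of ping-pong arguments, so we do not produce free subgroups.

\begin{problem}[Free subgroups]
Does every group acting minimally on a closed surface of negative Euler characteristic contain a non-abelian free subgroup?
\end{problem}

For cyclic groups, \cite{JKP} goes beyond the trichotomy and describes which complementary domains can be periodic.

\begin{problem}[Proper minimal sets]
Let $\M$ be a connected minimal set of an amenable group of surface homeomorphisms. Which components of its complement can have a finite orbit, and which groups can be induced on $\M$?
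\end{problem}

\end{document}
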